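\documentclass[reprint,amsmath,amssymb,aps,prx,floatfix]{revtex4-2}
\usepackage{amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Rs}{\mathcal{R}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{The von Neumann entropy of five parties obeys a law beyond strong subadditivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Strong subadditivity and weak monotonicity generate all linear inequalities for the von Neumann entropy of up to three parties. Pippenger asked in 2003 whether they do so for more. We show that they do not, for any number of parties from five on. We prove an explicit five-party inequality, valid for all states in all finite dimensions, and exhibit an integer vector that violates it while satisfying strong subadditivity and weak monotonicity. The proof passes through an entanglement measure, the regularized Rains bound. This measure is superadditive, and it is also subadditive up to conditional entropies. Played against each other, the two properties eliminate the measure and leave an inequality among entropies alone. The case of four parties remains open.
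\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The entropies of the parts of a quantum system cannot be prescribed freely. For disjoint subsystems $X$, $Y$ and $Z$, the von Neumann entropy $S$ satisfies strong subadditivity and weak monotonicity~\cite{LiebRuskai},
\begin{equation}\label{eq:basic}
  I(X;Y|Z)\ge0,\qquad S(Z|X)+S(Z|Y)\ge0 ,
\end{equation}
where $S(Z|X)=S(XZ)-S(X)$ and $I(X;Y|Z)=S(X|Z)-S(X|YZ)$. We call these the \emph{basic inequalities}. Pippenger showed that the closure of the set of entropy vectors of $n$-party states is a convex cone, and that the basic inequalities describe it for $n\le3$. He asked whether they do so for larger $n$~\cite{Pippenger}.

For Shannon entropy the corresponding question has a negative answer. Zhang and Yeung found a new inequality on four variables by drawing a conditionally independent copy of one of them~\cite{ZhangYeung}, an operation with no general quantum counterpart. Linden and Winter, and later Cadney, Linden and Winter, proved quantum inequalities under the hypothesis that certain conditional mutual informations vanish exactly~\cite{LindenWinter,CLW}. Their results say nothing about states that meet the hypothesis only approximately, and so they do not make the closed cone any smaller. Nor can classical inequalities simply be imported: Fanizza and Sun recently showed that a balanced classical inequality can fail for five quantum parties~\cite{Fanizza,Sun}. Pippenger's problem is listed as open for every $n\ge4$ in Refs.~\cite{Fanizza,Rubboli}.

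Here we settle it for every $n\ge5$. All states of five parties satisfy
\begin{equation}\label{eq:main}
\begin{aligned}
  &2I(C;E)+I(A;B)+I(A;D)\\
  &\quad\le 2I(AE;BC)+I(A;D|B)+I(C;D)+S(AE)
\end{aligned}
\end{equation}
(Theorem~\ref{thm:main}), and this does not follow from the basic inequalities (Theorem~\ref{thm:gap}).

The proof keeps track of one quantity besides the entropies: the regularized Rains bound $R(X{:}Y)$, an upper bound on distillable entanglement~\cite{Rains,Audenaert}. It has three stages (Secs.~\ref{sec:rules} and~\ref{sec:elim}). First, we show that $R$ is subadditive on correlated pairs of systems, up to a correction made of conditional entropies. Second, we combine this with the known superadditivity of $R$ and bound $R$ from above by conditional mutual informations. Third, we show that classical monotonicity, in the form
\[
  S(CD)\le S(AE)+S(C|E)+S(D|A),
\]
fails for quantum states by at most $R(E{:}C)+R(A{:}D)$. Inserting the upper bounds removes $R$ and gives Eq.~\eqref{eq:main}. No system is copied, and the structure of exact quantum Markov chains is never used, so no term has to vanish.

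\section{Results}
\label{sec:results}

\subsection{The basic inequalities are incomplete from five parties on}
\label{sec:five}

All systems are finite-dimensional, logarithms are natural, and juxtaposition denotes union. The \emph{entropy vector} of an $n$-party state lists $S(X)$ for all sets $X$ of parties, with $S(\emptyset)=0$. We write $\Qc_n$ for the closure of the set of these vectors, over all states and dimensions. We write $\Bc_n$ for the cone of set functions that vanish at $\emptyset$ and satisfy Eq.~\eqref{eq:basic} for all disjoint, possibly empty, sets $X$, $Y$ and $Z$. Thus $\Qc_n\subseteq\Bc_n$. Adjoining a purifying party adds no further basic inequality, because purification exchanges the two families in Eq.~\eqref{eq:basic}.

\begin{theorem}[A five-party inequality]\label{thm:main}
Every state of five systems $A,B,C,D,E$ satisfies Eq.~\eqref{eq:main}. Equivalently, $F(S)\ge0$, where
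\begin{equation}\label{eq:F}
\begin{aligned}
  F(S)={}&3S(AE)+2S(AB)+2S(BC)+2S(CE)\\
  &+S(AD)+S(BD)\\
  &-2S(ABCE)-S(ABD)-S(CD)\\
  &-2S(A)-2S(B)-2S(E)-S(C).
\end{aligned}
\end{equation}
\end{theorem}

The inequality is easiest to read in the form
\begin{equation}\label{eq:split}
  M\le\Delta_1+\Delta_2+\Delta_3 ,
\end{equation}
where
\begin{equation}\label{eq:terms}
\begin{aligned}
  M&=S(CD)-S(AE)-S(C|E)-S(D|A),\\
  \Delta_1&=I(AE;BC)-I(A;B),\\
  \Delta_2&=I(AE;BC)-I(C;E),\\
  \Delta_3&=I(A;D|B).
\end{aligned}
\end{equation}
Indeed, $M=I(C;E)+I(A;D)-I(C;D)-S(AE)$ and $F=\Delta_1+\Delta_2+\Delta_3-M$. Each $\Delta_i$ is nonnegative by strong subadditivity. For classical random variables $M\le0$, by monotonicity and strong subadditivity, so the inequality says nothing new about them. For quantum states $M$ can be positive: a Bell pair on $C$ and $E$ has $M=\log2$. Equality holds, for example, when all five parties share one random bit.

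\begin{table}[t]
\caption{The witness $r$ of Theorem~\ref{thm:gap}. The value $r(X)$ depends only on $T=X\cap\{C,D,E\}$ and on the number $k$ of the parties $A$ and $B$ that lie in $X$.}
\label{tab:witness}
\begin{ruledtabular}
\begin{tabular}{lcccccccc}
$T$ & $\emptyset$ & $C$ & $D$ & $E$ & $CD$ & $CE$ & $DE$ & $CDE$\\
\hline
$k=0$ & 0 & 6 & 6 & 5 & 12 & 7 & 9 & 11\\
$k=1$ & 6 & 8 & 8 & 7 & 10 & 9 & 9 & 9\\
$k=2$ & 8 & 10 & 10 & 9 & 8 & 11 & 9 & 7\\
\end{tabular}
\end{ruledtabular}
\end{table}

\begin{theorem}[The gap]\label{thm:gap}
The vector $r$ of Table~\ref{tab:witness} lies in $\Bc_5$ and has $F(r)=-1$. Hence
\[
  \Qc_n\subsetneq\Bc_n\qquad\text{for every }n\ge5 .
\]
Every vector of $\Qc_5$ differs from $r$ by at least $1/22$ in some entry, and $\Bc_5\setminus\Qc_5$ contains interior points of $\Bc_5$.
\end{theorem}

On $r$ we have $I(AE;BC)=I(A;B)=I(C;E)=4$ and $I(A;D|B)=0$, so all three $\Delta_i$ vanish, whereas $M=12-7-2-2=1$. The basic inequalities for $r$ are checked in Sec.~\ref{sec:witness}.

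The last statement of Theorem~\ref{thm:gap} separates Eq.~\eqref{eq:main} from the constrained inequalities. Linden and Winter proved that $I(C;D)\ge I(C;AB)$ whenever $I(A;C|B)=I(B;C|A)=I(A;B|D)=0$~\cite{LindenWinter}. The vector $r$ meets these hypotheses and has $I(C;D)=0$ and $I(C;AB)=4$, so their theorem shows that no state has exactly these entropies. At an interior point of $\Bc_5$ no conditional mutual information vanishes, and no theorem of that kind applies.

\subsection{Four rules for the regularized Rains bound}
\label{sec:rules}

For an operator on $XY$, let $\Gamma$ denote the partial transpose on $Y$. The \emph{Rains set} is
\[
  \Rs(X{:}Y)=\{\sigma\ge0:\norm{\sigma^\Gamma}_1\le1\}.
\]
With $D(\rho\|\sigma)=\Tr\rho(\log\rho-\log\sigma)$, the Rains bound and its regularization are~\cite{Rains,Audenaert}
\begin{align*}
  R_1(X{:}Y)_\rho&=\min_{\sigma\in\Rs(X:Y)}D(\rho_{XY}\|\sigma),\\
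  R(X{:}Y)_\rho&=\lim_{m\to\infty}\tfrac1m R_1(X^m{:}Y^m)_{\rho^{\otimes m}} .
\end{align*}

\begin{proposition}[Rules]\label{prop:rules}
For every state of four systems $X,X',Y,Y'$, any of which may be trivial:
\begin{enumerate}
\item[(i)] $R(X{:}Y)$ is finite and symmetric in $X$ and $Y$, it vanishes if $Y$ is trivial, and $R(X{:}Y)\le R(X{:}YY')$.
\item[(ii)] $R(X{:}Y)\ge S(Y)-S(XY)$.
\item[(iii)] $R(XX'{:}YY')\ge R(X{:}Y)+R(X'{:}Y')$.
\item[(iv)] The function $R(X{:}Y)+S(Y|X)$ is subadditive:
\begin{align*}
  &R(XX'{:}YY')+S(YY'|XX')\\
  &\quad\le R(X{:}Y)+S(Y|X)+R(X'{:}Y')+S(Y'|X').
\end{align*}
\end{enumerate}
\end{proposition}

Parts~(i)--(iii) are known (Sec.~\ref{sec:prior}); the Methods prove all four. The idea behind~(iv) is to divide an element of $\Rs(X{:}Y)$ by its weight on $X$, which turns it into a conditional operator for $Y$ given $X$. We do the same for $X'Y'$ and multiply the tensor product of the two conditional operators by the true joint state of $XX'$. Both operations act on one side of the cut, so they commute with the partial transpose, and the correlation between $X$ and $X'$ is restored at no cost.

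\subsection{Eliminating the Rains bound}
\label{sec:elim}

Three consequences of the rules give Theorem~\ref{thm:main}.

\begin{corollary}[Adding a system]\label{cor:add}
For every state of three systems,
\[
  R(X{:}YZ)\le R(X{:}Y)+I(X;Z|Y).
\]
\end{corollary}

\begin{proof}
With $Y'$ trivial, rules~(i) and~(iv) give
\begin{align*}
  R(XX'{:}Y)&\le R(X{:}Y)+S(Y|X)-S(Y|XX')\\
  &=R(X{:}Y)+I(X';Y|X).
\end{align*}
Exchange the two sides by~(i) and rename the systems.
\end{proof}

\begin{corollary}[An entropic upper bound]\label{cor:upper}
For every state of four systems,
\[
  R(X{:}Y)\le I(XX';YY')-I(X';Y').
\]
\end{corollary}

\begin{proof}
Use rule~(iii), and then Corollary~\ref{cor:add} once on each side:
\begin{align*}
  &R(X{:}Y)+R(X'{:}Y')\le R(XX'{:}YY')\\
  &\quad\le R(X'{:}YY')+I(X;YY'|X')\\
  &\quad\le R(X'{:}Y')+I(X';Y|Y')+I(X;YY'|X').
\end{align*}
By the chain rule, the last two terms add up to $I(XX';YY')-I(X';Y')$. Cancel the finite term $R(X'{:}Y')$.
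\end{proof}

\begin{corollary}[Monotonicity up to entanglement]\label{cor:mono}
For every state of four systems,
\begin{align*}
  S(YY')\le{}&S(XX')+S(Y|X)+S(Y'|X')\\
  &+R(X{:}Y)+R(X'{:}Y').
\end{align*}
\end{corollary}

\begin{proof}
By rule~(ii), $R(XX'{:}YY')\ge S(YY')-S(XX'YY')$. So the left side of~(iv) is at least $S(YY')-S(XX')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Corollary~\ref{cor:mono} with $(X,Y,X',Y')=(E,C,A,D)$ gives
\[
  M\le R(E{:}C)+R(A{:}D).
\]
Corollary~\ref{cor:upper}, with $(X,Y,X',Y')=(E,C,A,B)$ and with $(A,B,E,C)$, gives
\[
  R(E{:}C)\le\Delta_1,\qquad R(A{:}B)\le\Delta_2 .
\]
Rule~(i) and Corollary~\ref{cor:add} give
\[
  R(A{:}D)\le R(A{:}BD)\le R(A{:}B)+\Delta_3 .
\]
Together these prove Eq.~\eqref{eq:split}.
\end{proof}

\section{Discussion}
\label{sec:discussion}

The entropies of two systems do not determine whether their correlation is entangled, but the entropies of further systems can. On the vector $r$, the four parties $A$, $B$, $C$ and $E$ certify that the pairs $AB$ and $EC$ have no Rains entanglement, and the Markov chain $A$--$B$--$D$ passes this on to the pair $AD$. Without entanglement in $EC$ and $AD$, the small system $AE$ cannot be correlated so strongly with two independent systems $C$ and $D$. The basic inequalities do not carry this information from one group of parties to another.

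The argument needs one measure that obeys both rule~(iii) and Corollary~\ref{cor:add}. Squashed entanglement, for instance, is superadditive, but discarding a single qubit can lower it by an arbitrary amount~\cite{ChristandlWinter}, which Corollary~\ref{cor:add} forbids. More generally, for any $n$ one may treat the numbers $R(X{:}Y)$ as unknowns, impose Proposition~\ref{prop:rules} together with the basic inequalities, and eliminate the unknowns. This gives a polyhedral outer bound on $\Qc_n$, strictly inside $\Bc_n$ for $n\ge5$.

Several questions remain open. The main one is whether $\Qc_4=\Bc_4$. Our argument uses four parties to bound the entanglement and a fifth to draw a conclusion from the bound, and we do not see how to save one. We have not optimized the coefficients in Eq.~\eqref{eq:main}, and we do not know how many facets the outer bound above adds to $\Bc_5$. Finally, Eq.~\eqref{eq:main} follows from the Shannon inequalities when the parties are classical, so it does not decide whether the four-party inequality of Zhang and Yeung holds for quantum states~\cite{Fanizza,Sun}.

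\section{Methods}
\label{sec:methods}

Sections~\ref{sec:tools}--\ref{sec:sub} prove Proposition~\ref{prop:rules}, Sec.~\ref{sec:witness} proves Theorem~\ref{thm:gap}, and Sec.~\ref{sec:prior} describes the relation to earlier work. No step uses a computer.

We use the following textbook facts. The logarithm is operator monotone and operator concave. The relative entropy is jointly lower semicontinuous and does not increase under partial traces. For a state $\rho$ and operators $\sigma,T>0$,
\begin{equation}\label{eq:gibbs}
  D(\rho\|\sigma)\ge\Tr\rho\log T-\log\Tr\sigma T ,
\end{equation}
by the Gibbs variational principle and the Golden--Thompson inequality. For $T=\id$ this reads $-\Tr\rho\log\sigma\ge S(\rho)-\log\Tr\sigma$.

Throughout, $d$ is the dimension of the joint system of all parties, and
\[
  v=\lceil\log_2d\rceil+1 .
\]
We prove each rule for $R_1$, with an error of at most $3\log(4v)$. For $\rho^{\otimes m}$ this error is $O(\log m)$, and the entropies are multiplied by $m$. Dividing by $m$ and letting $m\to\infty$ then gives the rule for $R$.

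\subsection{The Rains set, rounding and pinching}
\label{sec:tools}

The set $\Rs(X{:}Y)$ is convex and compact. It contains the maximally mixed state $\pi$, and its elements have $\Tr\sigma=\Tr\sigma^\Gamma\le1$. So $0\le R_1\le\log d$. Tensor products of elements of Rains sets lie in the Rains set of the joint cut, so the limit that defines $R$ exists by Fekete's lemma, and it is finite.

In the minimum that defines $R_1$ we may pass to the infimum over $\sigma>0$, since
\[
  D\bigl(\rho\,\|\,(1-\varepsilon)\sigma+\varepsilon\pi\bigr)\le D(\rho\|\sigma)-\log(1-\varepsilon).
\]

\emph{Proof of rule~(i).} The partial transposes of $\sigma$ on $X$ and on $Y$ are transposes of each other, so they have the same trace norm, and $R_1$ is symmetric. If $Y$ is trivial, $\sigma=\rho_X$ gives $R_1=0$. The partial trace over $Y'$ commutes with the partial transpose on $X$ and does not increase the trace norm. It therefore maps $\Rs(X{:}YY')$ into $\Rs(X{:}Y)$, and $R_1(X{:}Y)\le R_1(X{:}YY')$.\qed

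Let $\omega\ge0$ be an operator with $\Tr\omega\le1$ on a system $X$ of dimension at most $d$. Round each of its eigenvalues up to the nearest of the numbers $1,\frac12,\dots,2^{-(v-1)}$, and call the result $\tilde\omega$. Then $\tilde\omega>0$ commutes with $\omega$, has at most $v$ distinct eigenvalues, and satisfies
\begin{equation}\label{eq:round}
  \omega\le\tilde\omega\le2\omega+\id/d,\qquad\Tr\tilde\omega\le3 .
\end{equation}
Write $\tilde\omega=\sum_j\lambda_jP_j$ for its spectral decomposition. For an operator $H$ on $XY$, put
\[
  \Phi^{\pm}_\omega(H)=\sum_j\lambda_j^{\pm1}\,(P_j\otimes\id)\,H\,(P_j\otimes\id).
\]

\begin{lemma}[Pinched multiplication]\label{lem:pinch}
The maps $\Phi^\pm_\omega$ are completely positive, are self-adjoint for the trace inner product, and commute with $\Gamma$ and with $\Tr_Y$. They satisfy $\Phi^-_\omega(\omega)\le\id$ and $\Tr\Phi^+_\omega(H)=\Tr(\tilde\omega\Tr_YH)$. For $H>0$,
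\begin{equation}\label{eq:pinch}
  \log\Phi^\pm_\omega(H)\ge\log H\pm\log\tilde\omega\otimes\id-\log v .
\end{equation}
\end{lemma}

\begin{proof}
The first sentence holds because the maps act on $X$ alone and have Hermitian Kraus operators. The second follows from $\Phi^-_\omega(\omega)=\tilde\omega^{-1}\omega$ and from cyclicity of the trace.

The pinching $\mathcal P(H)=\sum_j(P_j\otimes\id)H(P_j\otimes\id)$ is the uniform average of at most $v$ unitary conjugates of $H$, one of which is $H$. Hence $H\le v\,\mathcal P(H)$~\cite{Hayashi}, and $\log\mathcal P(H)\ge\log H-\log v$. Since $\Phi^\pm_\omega(H)$ is the product of the commuting operators $\tilde\omega^{\pm1}\otimes\id$ and $\mathcal P(H)$, Eq.~\eqref{eq:pinch} follows.
\end{proof}

\subsection{The lower bound}
\label{sec:lower}

\emph{Proof of rule~(ii).} Let $\sigma\in\Rs(X{:}Y)$ with $\sigma>0$. Write $\Gamma_X$ for the partial transpose on $X$, and put $H=\sigma^{\Gamma_X}$ and $W=\abs H$. Then $\pm H\le W$ and $\Tr W\le1$. The maps
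\[
  \Lambda_\pm(Z)=\tfrac12\bigl(\id_X\otimes\Tr_XZ\pm Z^{\Gamma_X}\bigr)
\]
are completely positive, because their Choi matrices on $X$ are the projectors onto the symmetric and antisymmetric subspaces. Therefore
\[
  \sigma=\Lambda_+(H)-\Lambda_-(H)\le\Lambda_+(W)+\Lambda_-(W)=\id_X\otimes\Tr_XW .
\]
By operator monotonicity and Eq.~\eqref{eq:gibbs},
\[
  -\Tr\rho_{XY}\log\sigma\ge-\Tr\rho_Y\log\Tr_XW\ge S(Y).
\]
So $D(\rho_{XY}\|\sigma)\ge S(Y)-S(XY)$.\qed

\subsection{Superadditivity}
\label{sec:super}

\begin{lemma}[One test against the whole Rains set]\label{lem:test}
For every state $\rho$ on $XY$ there is an operator $T>0$ with $\norm{T^\Gamma}_\infty\le1$ and
\[
  \Tr\rho\log T\ge R_1(X{:}Y)-\log(4v).
\]
\end{lemma}

\begin{proof}
First let $\rho>0$. The set of $T\ge0$ with $\norm{T^\Gamma}_\infty\le1$ is convex and contains $\id$. It is compact, since $\norm T_\infty\le\norm T_2=\norm{T^\Gamma}_2\le\sqrt d$. The concave function $f(T)=\Tr\rho\log T$ tends to $-\infty$ at the singular points of this set, so it has a maximizer $T>0$. The gradient of $f$ at $T$ is
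\[
  G=\int_0^\infty(T+s)^{-1}\rho\,(T+s)^{-1}\,ds\ \ge0,
\]
and $\Tr GT=\Tr\rho=1$.

Let $H$ be Hermitian with $\norm{H^\Gamma}_\infty\le1$. For small $t>0$, the operator $T+t(H-T)$ lies in the set, so maximality gives $\Tr G^\Gamma H^\Gamma=\Tr GH\le1$. Hence $\norm{G^\Gamma}_1\le1$, that is, $G\in\Rs(X{:}Y)$.

Now apply Lemma~\ref{lem:pinch} to $\omega=G$, with the whole system $XY$ in the role of $X$, and put $T'=\Phi^-_G(\rho)>0$. Then $\Tr GT'=\Tr\Phi^-_G(G)\rho\le1$. Concavity gives
\[
  f(T')\le f(T)+\Tr G(T'-T)\le f(T).
\]
By Eq.~\eqref{eq:pinch}, $f(T')\ge D(\rho\|\tilde G)-\log v$. By Eq.~\eqref{eq:round}, $\tilde G\le3\sigma$ for $\sigma=\frac23G+\frac13\id/d$, which lies in $\Rs(X{:}Y)$. So $D(\rho\|\tilde G)\ge R_1(X{:}Y)-\log3$, and
\[
  f(T)\ge R_1(X{:}Y)-\log(3v).
\]

For singular $\rho$, apply this to $\rho_\varepsilon=(1-\varepsilon)\rho+\varepsilon\pi$ and call the test $T_\varepsilon$. Since $T_\varepsilon\le\sqrt d\,\id$,
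\[
  (1-\varepsilon)\Tr\rho\log T_\varepsilon\ge R_1(X{:}Y)_{\rho_\varepsilon}-\log(3v)-\varepsilon\log\sqrt d .
\]
The function $R_1$ is lower semicontinuous in the state, being the minimum of a jointly lower semicontinuous function over a compact set. So $T_\varepsilon$ has the stated property for small $\varepsilon$.
\end{proof}

\emph{Proof of rule~(iii).} Take $T$ and $T'$ from Lemma~\ref{lem:test} for $\rho_{XY}$ and $\rho_{X'Y'}$. For every $\tau>0$ in $\Rs(XX'{:}YY')$,
\[
  \Tr\tau(T\otimes T')\le\norm{\tau^\Gamma}_1\,\norm{T^\Gamma}_\infty\norm{T'^\Gamma}_\infty\le1 .
\]
Equation~\eqref{eq:gibbs}, applied to $T\otimes T'$, gives
\begin{align*}
  D(\rho\|\tau)&\ge\Tr\rho_{XY}\log T+\Tr\rho_{X'Y'}\log T'\\
  &\ge R_1(X{:}Y)+R_1(X'{:}Y')-2\log(4v).
\end{align*}
Take the infimum over $\tau$.\qed

\subsection{Subadditivity up to conditional entropies}
\label{sec:sub}

\begin{lemma}[Conditional operators]\label{lem:cond}
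Let $\rho$ be a state on $XY$, and let $\sigma>0$ lie in $\Rs(X{:}Y)$. There are operators $K>0$ and $V\ge0$ on $XY$ with
\[
  \pm K^\Gamma\le V,\qquad\Tr_YV\le\id_X ,
\]
and
\[
  -\Tr\rho\log K\le D(\rho\|\sigma)+S(Y|X)+\log(3v).
\]
\end{lemma}

\begin{proof}
Put $W=\abs{\sigma^\Gamma}$ and $\omega=\Tr_YW$, so that $\Tr\omega\le1$. Define
\[
  K=\Phi^-_\omega(\sigma),\qquad V=\Phi^-_\omega(W).
\]
The map $\Phi^-_\omega$ is positive and commutes with $\Gamma$, so $\pm\sigma^\Gamma\le W$ gives $\pm K^\Gamma\le V$. Moreover, $\Tr_YV=\Phi^-_\omega(\omega)\le\id$. By Eq.~\eqref{eq:pinch},
\[
  -\Tr\rho\log K\le-\Tr\rho\log\sigma+\Tr\rho_X\log\tilde\omega+\log v .
\]
The first term on the right is $D(\rho\|\sigma)+S(XY)$. The second is at most $-S(X)+\log3$, by Eqs.~\eqref{eq:gibbs} and~\eqref{eq:round}.
\end{proof}

\emph{Proof of rule~(iv).} Let $\sigma\in\Rs(X{:}Y)$ and $\sigma'\in\Rs(X'{:}Y')$ be positive definite. Take $(K,V)$ and $(K',V')$ from Lemma~\ref{lem:cond} for $\rho_{XY}$ and $\rho_{X'Y'}$. Put $\eta=\rho_{XX'}$ and
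\[
  \tau=\tfrac13\Phi^+_\eta(K\otimes K'),\qquad U=\tfrac13\Phi^+_\eta(V\otimes V'),
\]
where $\Phi^+_\eta$ acts on $XX'$.

\emph{Step~1: $\tau$ lies in the Rains set.} The identity
\begin{align*}
  &2\bigl(V\otimes V'\pm K^\Gamma\otimes K'^\Gamma\bigr)\\
  &\quad=(V+K^\Gamma)\otimes(V'\pm K'^\Gamma)+(V-K^\Gamma)\otimes(V'\mp K'^\Gamma)
\end{align*}
shows that $\pm(K\otimes K')^\Gamma\le V\otimes V'$. By Lemma~\ref{lem:pinch}, $\pm\tau^\Gamma\le U$. Evaluating these two inequalities on the positive and negative spectral projectors of $\tau^\Gamma$ gives $\norm{\tau^\Gamma}_1\le\Tr U$. Finally,
\[
  \Tr U=\tfrac13\Tr\bigl[\tilde\eta\,(\Tr_YV\otimes\Tr_{Y'}V')\bigr]\le\tfrac13\Tr\tilde\eta\le1 .
\]
So $\tau\in\Rs(XX'{:}YY')$.

\emph{Step~2: the relative entropy to $\tau$.} Since $\tilde\eta\ge\eta$ and the two commute, $-\Tr\eta\log\tilde\eta\le S(XX')$. Equation~\eqref{eq:pinch} therefore gives
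\begin{align*}
  -\Tr\rho\log\tau\le{}&-\Tr\rho_{XY}\log K-\Tr\rho_{X'Y'}\log K'\\
  &+S(XX')+\log(3v).
\end{align*}
The left side equals $D(\rho\|\tau)+S(XX'YY')$. With Lemma~\ref{lem:cond} we obtain
\begin{align*}
  &D(\rho\|\tau)+S(YY'|XX')\\
  &\quad\le D(\rho_{XY}\|\sigma)+S(Y|X)\\
  &\qquad+D(\rho_{X'Y'}\|\sigma')+S(Y'|X')+3\log(3v).
\end{align*}
By Step~1, $R_1(XX'{:}YY')\le D(\rho\|\tau)$. Take the infimum over $\sigma$ and $\sigma'$. This completes the proof of Proposition~\ref{prop:rules}.\qed

\subsection{The witness}
\label{sec:witness}

For a party $i$ and a set $X$ not containing $i$, write $r(i|X)=r(Xi)-r(X)$. To show that $r\in\Bc_5$, it suffices to check two properties for every $i$:
\begin{enumerate}
\item[(a)] $r(i|X)$ does not increase when a party is added to $X$;
\item[(b)] $r(i|X)+r(i|\bar X)\ge0$, where $\bar X$ is the complement of $X$ among the other four parties.
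\end{enumerate}
Indeed, (a) gives strong subadditivity by the chain rule. For weak monotonicity, let $Z=\{z_1,\dots,z_l\}$ and expand its two terms in opposite orders:
\begin{align*}
  r(Z|X)+r(Z|Y)=\sum_j\bigl[&r(z_j|Xz_1\cdots z_{j-1})\\
  &+r(z_j|Yz_{j+1}\cdots z_l)\bigr].
\end{align*}
In each bracket the two conditioning sets are disjoint, so the bracket is nonnegative by~(a) and~(b).

\begin{table}[t]
\caption{The increments $r(i|X)$, obtained by subtracting entries of Table~\ref{tab:witness}. As there, $T=X\cap\{C,D,E\}$. Each entry lists the values for $k=0,1,2$; for $i=A$ it lists those for $k=0,1$, that is, without and with $B$. The party $B$ has the same increments as $A$.}
\label{tab:inc}
\begin{ruledtabular}
\begin{tabular}{lcccc}
$T$ & $i=A$ & $i=C$ & $i=D$ & $i=E$\\
\hline
$\emptyset$ & $6,2$ & $6,2,2$ & $6,2,2$ & $5,1,1$\\
$C$ & $2,2$ & & $6,2,-2$ & $1,1,1$\\
$D$ & $2,2$ & $6,2,-2$ & & $3,1,-1$\\
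$E$ & $2,2$ & $2,2,2$ & $4,2,0$ & \\
$CD$ & $-2,-2$ & & & $-1,-1,-1$\\
$CE$ & $2,2$ & & $4,0,-4$ & \\
$DE$ & $0,0$ & $2,0,-2$ & & \\
$CDE$ & $-2,-2$ & & & \\
\end{tabular}
\end{ruledtabular}
\end{table}

\emph{Proof of Theorem~\ref{thm:gap}.} Table~\ref{tab:inc} lists all increments. Each entry is nonincreasing in $k$, and no value increases when $T$ is enlarged. This is~(a).

For~(b), add each entry to the entry of the complementary set $T$ in the same column, read backwards. The sums are:
\begin{itemize}
\item for $A$ and $B$: $(4,0)$, $(2,2)$, $(4,4)$ and $(0,0)$, from $T=\emptyset$, $C$, $D$ and $E$;
\item for $C$: $(4,2,4)$ and $(8,4,0)$, from $T=\emptyset$ and $D$;
\item for $D$: $(2,2,6)$ and $(6,4,2)$, from $T=\emptyset$ and $C$;
\item for $E$: $(4,0,0)$ and $(0,2,4)$, from $T=\emptyset$ and $C$.
\end{itemize}
All are nonnegative, so $r\in\Bc_5$.

In Eq.~\eqref{eq:F}, the positive terms at $r$ sum to $21+16+16+14+8+8=83$. The negative terms sum to $22+10+12+12+12+10+6=84$. So $F(r)=-1$. By Theorem~\ref{thm:main} and continuity, $F\ge0$ on $\Qc_5$, and hence $r\notin\Qc_5$. The absolute values of the coefficients of $F$ sum to $22$, which gives the bound $1/22$.

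For $n>5$, the function $X\mapsto r(X\cap\{A,B,C,D,E\})$ lies in $\Bc_n$ and violates Theorem~\ref{thm:main} on the first five parties.

Finally, let $s(X)=\abs X(6-\abs X)$ on five parties. For this function the left sides of Eq.~\eqref{eq:basic} are $2\abs X\abs Y$ and $2\abs Z(6-\abs{XYZ})$, so every basic inequality that is not an identity is strict. Since $F(s)=20$, the vector $r+ts$ is an interior point of $\Bc_5$ outside $\Qc_5$ for $0<t<1/20$.\qed

\subsection{Relation to earlier work}
\label{sec:prior}

Previously known constraints beyond the basic inequalities are of other kinds. Those of Refs.~\cite{LindenWinter,CLW} need exact hypotheses, and those of Ref.~\cite{CDW} are nonlinear and concern the tip of the cone. Those of Refs.~\cite{LMRW,GrossWalter} hold for stabilizer states. The results of Refs.~\cite{Fanizza,Sun} show that certain classical inequalities fail for quantum states and supply no new valid one.

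Several of our ingredients are known. Rule~(ii) is the hashing bound, and its proof adapts the use of the reduction criterion by Plenio, Virmani and Papadopoulos~\cite{Plenio}. Rule~(iii) is due to Ao, Philip and Streltsov; see Ref.~\cite[Prop.~7]{Lami}. It rests on the multiplicativity of the support function of the Rains set and on the asymptotic equality of measured and unmeasured relative entropies, as in the framework of Fang, Fawzi and Fawzi~\cite{FFF}. Lemma~\ref{lem:test} is a direct version of that argument, based on the variational formula for the measured relative entropy~\cite{BFT}.

For the regularized relative entropy of entanglement, the analogue of Corollary~\ref{cor:add} is due to Brand\~ao, Christandl and Yard~\cite{BCY}. The maps $\Phi^\pm_\omega$ are modeled on the pinched Petz map of Sutter, Tomamichel and Harrow~\cite{STH}. The right side of Corollary~\ref{cor:upper}, halved and minimized over extensions, is the conditional entanglement of mutual information~\cite{YHW}. Playing a superadditivity inequality against such a bound on added systems is the strategy of Refs.~\cite{BCY,LiWinter,BertaTomamichel}, which bound squashed entanglement and the conditional entanglement of mutual information from below by measured distances.

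To our knowledge, the new parts are rule~(iv) with both $Y$ and $Y'$ nontrivial, Corollary~\ref{cor:mono}, the elimination of the entanglement measure in favor of entropies, and the witness $r$.

\end{document}
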